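# Direct sums of function germs: a proof of Thom's conjecture

Claude

*Autonomous unpublished manuscript*

## Abstract

Thom conjectured that the decomposition of a germ of an analytic function into a sum of indecomposable germs in independent variables is unique up to a change of coordinates. We prove this for all real and complex analytic or formal germs with a critical point at the origin, isolated or not. Once the quadratic and the zero summands are removed, the tangent spaces and the critical schemes of the summands are canonical. We also show that formal decomposability implies analytic decomposability, extend uniqueness to smooth germs of finite codimension, and recognize direct sums of isolated singularities from their Milnor algebras.

## Contents

§0. Introduction

§1. Decompositions and their critical slices

§2. Automorphisms of a direct sum

§3. Comparison of two decompositions

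§4. Formal, analytic and smooth germs

§5. Milnor algebras and tensor products

References

## §0. Introduction

**0.1. Direct sums.** Let $K$ be $\mathbf R$ or $\mathbf C$. Unless stated otherwise, a *germ* is a power series over $K$ in finitely many variables, without constant and linear terms. We work either with convergent series throughout or with formal series throughout. Two germs are *equivalent*, $f\sim g$, if they differ by an invertible change of coordinates.

The *direct sum* of Sebastiani and Thom [ST] is
$$(f\oplus g)(x,y)=f(x)+g(y).$$
A germ in at least one variable is *indecomposable* if it is not equivalent to a direct sum of two germs, each in at least one variable. By induction on the number of variables, every germ is equivalent to a sum of indecomposable ones.

Thom conjectured that this finest decomposition is unique up to analytic equivalence. We take the statement from [BBKT, §3], where its source and history are discussed. Our main result confirms it.

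**0.1.1. Theorem.** *Let $f_1,\dots,f_r$ and $g_1,\dots,g_s$ be indecomposable germs, real or complex, analytic or formal. If*
$$f_1\oplus\dots\oplus f_r\sim g_1\oplus\dots\oplus g_s,$$
*then $r=s$ and, after renumbering, $f_i\sim g_i$ for all $i$.*

The product of these equivalences is a coordinate change which preserves the sum and carries one decomposition to the other. Thus equivalence classes of germs form a free commutative monoid. In particular, $f\oplus h\sim g\oplus h$ implies $f\sim g$, and so does $f^{\oplus k}\sim g^{\oplus k}$ for $k\ge1$.

Nothing is assumed about the critical locus. The remaining hypotheses cannot be dropped: a linear term absorbs every summand, since $x\oplus g\sim x\oplus 0$, and in characteristic $p$ we have $x^p+y^p=(x+y)^p$.

The closest earlier results are of three kinds.

(i) For homogeneous forms of degree at least three, uniqueness is due to Harrison [Ha]; see also Kleppe [Kl]. The conjecture is also known for quasi-homogeneous functions; see [BBKT, §3]. Beyond this class we know of no proof, even for isolated critical points.

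(ii) Cancellation of a non-degenerate quadratic summand is the uniqueness part of the splitting lemma. A recent treatment is [GP].

(iii) Hauser and Müller [HM] proved cancellation for Cartesian products of analytic space germs, and unique factorization for formal and for algebraic ones.

The critical scheme of a direct sum is a Cartesian product, but the conjecture does not follow formally from (iii). The critical scheme does not determine the function, and it can have factors which are not summands. For example, let $g=x^5+y^5+x^2y^2$, an isolated singularity which is not quasi-homogeneous. The critical scheme of $e^tg$ is the product of a line and a fat point, although $e^tg$ has no zero summand.

**0.2. Plan of the paper.** In §1 we reduce the problem to *essential* germs. These are the germs of order at least three which are not annihilated by any vector field that is non-zero at the origin. Every isolated critical point of order at least three is essential.

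Even for an essential germ $f$ on $X=(K^n,0)$, the submanifolds $X_i\subset X$ carrying the summands are not unique. For instance, the flow of $y^2\partial_x-x^2\partial_y$ preserves $x^3+y^3$ and moves both axes. What is unique is the scheme-theoretic intersection $S(X_i)$ of $X_i$ with the critical scheme of $f$. We call it the *critical slice*.

**0.2.1. Theorem.** *Let $X=X_1\times\dots\times X_r=Y_1\times\dots\times Y_s$ be two decompositions of an essential germ $f$ into indecomposable summands. Then $r=s$ and, after renumbering, the tangent spaces at the origin and the critical slices coincide:*
$$TX_i=TY_i,\qquad S(X_i)=S(Y_i).$$
*There are isomorphisms $\psi_i:X_i\to Y_i$ whose product is an automorphism of $f$ tangent to the identity.*

The idea is to encode a decomposition of $f$ by a symmetry of $f\oplus f$, namely the exchange of the two copies of one summand. Two decompositions can then be compared inside a single automorphism group.

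In §2 we show that automorphisms tangent to the identity preserve all critical slices. In §3 we use three copies of $f$ to prove that the tangent projectors of any two decompositions commute. Two copies then suffice to refine one decomposition by the other, and Theorems 0.2.1 and 0.1.1 follow. The argument involves no limiting process of coordinate changes, so it treats convergent and formal germs alike.

The last two sections contain applications. In §4 we compare the formal, analytic and smooth categories. In the smooth category we assume a Łojasiewicz inequality, and we make no claim about arbitrary $C^\infty$ germs. In §5 we characterize direct sums of isolated singularities by their Milnor algebras and by their Frobenius manifolds.

## §1. Decompositions and their critical slices

**1.1. Notation.** Let $X\cong(K^n,0)$ be a manifold germ, with local ring $\mathcal O$, maximal ideal $\mathfrak m$ and tangent space $TX$ at the origin. For $f\in\mathfrak m^2$, let $J_f$ be the ideal of partial derivatives and $C_f\subset X$ the subgerm which it defines.

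Subgerms are not assumed to be reduced. By a *point* of $X$ we mean an $n$-tuple of elements of the maximal ideal of a finite-dimensional local $K$-algebra with residue field $K$. Points occurring in the same formula have values in the same algebra. Every ideal $I$ is the intersection of the ideals $I+\mathfrak m^N$, so a subgerm is determined by its points. A convergent subgerm and its completion have the same points.

Any subgerm $S$ lies in a submanifold with the same Zariski tangent space. To define one, take elements of the ideal of $S$ whose linear parts form a basis of the image of that ideal in $\mathfrak m/\mathfrak m^2$. We call such a submanifold a *hull* of $S$.

A *decomposition* of $f$ is an isomorphism $X\cong X_1\times\dots\times X_r$, with factors of positive dimension, under which $f=f_1\oplus\dots\oplus f_r$. We identify $X_i$ with the corresponding axis, so that $f_i=f|_{X_i}$, and put
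$$S(X_i)=C_f\cap X_i .$$
If $y$ denotes the coordinates on the other factors, the ideal of this slice is
$$(y)+J_f=(y)+J_{f_i}\mathcal O. \tag{1.1}$$
If $f\in\mathfrak m^3$, then $J_f\subset\mathfrak m^2$, and hence
$$TS(X_i)=TX_i. \tag{1.2}$$

**1.2. A slice determines its summand.** The first lemma is a classical consequence of Tougeron's implicit function theorem [T]. We include the proof.

**1.2.1. Lemma.** *Let $f\in\mathfrak m^3$ and $g-f\in J_f^2$. Then $g=f\circ\varphi$ for a coordinate change $\varphi$ tangent to the identity.*

**Proof.** Let $p$ be the column of partial derivatives of $f$, and write $g-f=p^tHp$ with a matrix $H$ over $\mathcal O$. Taylor's formula gives
$$f(x+w)=f(x)+p^tw+w^tR(x,w)\,w,$$
where $R(0,0)=0$ because $f\in\mathfrak m^3$. Put $\varphi(x)=x+B(x)p$. It suffices to solve
$$B+B^tR(x,Bp)\,B=H$$
for the matrix $B$. At $x=0$ the left side is identically $B$, so the implicit function theorem gives a solution. The entries of $p$ lie in $\mathfrak m^2$, so $\varphi$ is tangent to the identity. ∎

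**1.2.2. Lemma.** *Let $f=f_1(x)+f_2(y)$ on $X_1\times X_2$, with $f_1\in\mathfrak m^3$ and $f_2\in\mathfrak m^2$. Let $N$ be a submanifold such that $TN=TX_1$ and $N\supset S(X_1)$. Then there is an isomorphism $\psi:X_1\to N$ with $d\psi(0)=\mathrm{id}$ and $f\circ\psi=f_1$.*

**Proof.** The submanifold $N$ is a graph $y=u(x)$ with $du(0)=0$. By (1.1), the inclusion $N\supset S(X_1)$ means that the components of $u$ belong to $J_{f_1}$. Put $\gamma(x)=(x,u(x))$. Then
$$f\circ\gamma-f_1=f_2(u)\in J_{f_1}^2 .$$
By Lemma 1.2.1, $f\circ\gamma=f_1\circ\varphi$ with $\varphi$ tangent to the identity. Take $\psi=\gamma\circ\varphi^{-1}$. ∎

**1.3. Essential germs.** Recall that $f$ is *essential* if $f\in\mathfrak m^3$ and every vector field $v$ with $vf=0$ vanishes at the origin. The second condition says that $\dim J_f/\mathfrak mJ_f=n$. It is therefore unaffected by completion and by complexification.

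A direct sum is essential if and only if all its summands are. Indeed, a field annihilating one summand annihilates the sum. Conversely, let $v$ annihilate the sum. On the axis $X_i$ the differentials of the other summands vanish, so the $X_i$-component of $v|_{X_i}$ annihilates $f_i$.

Denote by $0_k$ the zero function of $k$ variables.

**1.3.1. Lemma.** *Every germ $f$ is equivalent to $q\oplus 0_k\oplus f^\circ$, where $q$ is a non-degenerate quadratic form and $f^\circ$ is essential. Any of the three terms may be absent. The number $k$ and the equivalence classes of $q$ and $f^\circ$ are determined by $f$.*

**Proof.** The splitting lemma gives $f=q(z)+g(y)$ with $g\in\mathfrak m^3$. If a field annihilating $g$ is non-zero at the origin, we rectify it and split off $0_1$. Repeating this proves existence.

The form $q$ is determined by the Hessian. Suppose that also $f=q'(z')+g'(y')$. The submanifold $N=\{z'=0\}$ contains $C_f$, and its tangent space is the kernel of the Hessian. Lemma 1.2.2 with $f_1=g$ and $f_2=q$ gives $g'=f|_N\sim g$.

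Finally, write $g=f^\circ(u)\oplus0_k(t)$. Restricting the equation $vg=0$ to $t=0$, we see that $\{v(0):vg=0\}$ is exactly the tangent space of the $t$-axis. This determines $k$. In any other such splitting, the axis of the essential summand is transversal to this space, so it projects isomorphically onto the $u$-space. Since $g$ factors through this projection, the two essential summands are equivalent. ∎

Consequently, an indecomposable germ is either equivalent to $\pm z^2$, or is $0_1$, or is essential.

## §2. Automorphisms of a direct sum

**2.1. Vector fields.** In this section $F$ is an essential germ. All assertions can be checked after completion and complexification, so we assume that $F$ is a complex formal series.

Let $F=F_1(x)+F_2(y)$, and let $I=(y)+J_F$ be the ideal of the first critical slice.

**2.1.1. Lemma.** *If $v$ is a formal vector field with $vF=0$, then $v(I)\subset I$.*

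**Proof.** Differentiating $vF=0$ shows that $v(J_F)\subset J_F$. It remains to prove that $v(y_j)\in I$. Write $v=\sum a_i\partial_{x_i}+\sum b_j\partial_{y_j}$, so that
$$\sum_i a_i\,\partial_{x_i}F_1+\sum_j b_j\,\partial_{y_j}F_2=0. \tag{2.1}$$

Let $\ell$ be a linear functional on $\mathbf C[[x]]$ vanishing on $J_{F_1}+(x)^N$. Applied to the coefficients of the monomials in $y$, it defines a $\mathbf C[[y]]$-linear map $\mathbf C[[x,y]]\to\mathbf C[[y]]$. This map kills the first sum in (2.1). Hence
$$\sum_j\ell(b_j)\,\partial_{y_j}F_2=0 .$$
Since $F_2$ is essential, each $\ell(b_j)$ vanishes at $y=0$. In other words, $\ell(b_j(x,0))=0$.

This holds for all $\ell$ and $N$, so $b_j(x,0)\in J_{F_1}$. By (1.1), $b_j\in I$. ∎

**2.2. From fields to automorphisms.** An *automorphism* of $F$ is a coordinate change $\varphi$ with $F\circ\varphi=F$. We write $d\varphi$ for its differential at the origin.

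**2.2.1. Proposition.** *Fix a decomposition of an essential germ $F$, and let $\varphi$ be an automorphism of $F$.*

*a) If $d\varphi=\mathrm{id}$, then $\varphi$ maps every critical slice onto itself.*

*b) In general, some positive power of $d\varphi$ preserves the tangent space of every factor.*

**Proof.** We treat one factor at a time, grouping the others together. So we may use the notation of 2.1.

a) The series $v=\log\varphi^*$ converges $\mathfrak m$-adically and is a derivation. It annihilates $F$ because $\varphi^*-1$ does. By Lemma 2.1.1, both $\varphi^*=\exp v$ and its inverse preserve $I$.

b) For $k\ge1$, let $G_k$ be the Zariski closure, in $\operatorname{Aut}(\mathcal O/\mathfrak m^{k+1})$, of the cyclic group generated by $\varphi^*$. It fixes the class of $F$. The homomorphisms $G_{k+1}\to G_k$ have closed dense image, so they are surjective. In characteristic zero, the induced maps of Lie algebras are then surjective as well.

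Thus every element of $\operatorname{Lie}G_1$ is the linear part of a formal vector field $v$ with $vF=0$. By Lemma 2.1.1, it preserves the image of $I$ in $\mathfrak m/\mathfrak m^2$. By (1.2), this image is the annihilator of the tangent space of the first factor. The identity component of $G_1$ therefore preserves it too, and this component has finite index. ∎

## §3. Comparison of two decompositions

**3.1. Exchanges.** Let $f$ be essential, and consider two decompositions
$$X=X_1\times X_2=Y_1\times Y_2 .$$
Put $T=TX$. Let $P$ be the projector onto $TX_1$ along $TX_2$, and $Q$ the projector onto $TY_1$ along $TY_2$.

The germ $f^{\oplus k}$ on $X^k$ is essential. For a transposition $t\in S_k$, let $\sigma_t:X^k\to X^k$ permute the $X_1$-components according to $t$ and leave the $X_2$-components in place. Define $\tau_t$ in the same way using $Y_1$ and $Y_2$. Both are involutive automorphisms of $f^{\oplus k}$. On the tangent space $T\otimes K^k$ we have
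$$d\sigma_t=1-2P\otimes\pi_t,\qquad d\tau_t=1-2Q\otimes\pi_t, \tag{3.1}$$
where $\pi_t=(1-t)/2$ is a projector of rank one.

**3.1.1. Proposition.** *The projectors $P$ and $Q$ commute.*

**Proof.** We may complexify. Take $k=3$. For two transpositions $t,t'$, put $g_{t,t'}=d(\sigma_t\tau_{t'})$.

First, *each $g_{t,t'}$ has finite order.* Apply Proposition 2.2.1 b) to the decomposition $X\times X\times X$. It shows that some power of $g_{t,t'}$ preserves each of the three copies of $T$. By (3.1), this power also fixes every vector $(w,w,w)$. Hence it is the identity.

Take $t=t'=(12)$ and restrict to $T\otimes(1,-1,0)$. We find that $(1-2P)(1-2Q)$ has finite order. So the involutions $1-2P$ and $1-2Q$ generate a finite dihedral group.

Suppose that they do not commute. Then $T$ contains an irreducible two-dimensional representation $V$ of this group. On $V$ both projectors have rank one, and the product of the two involutions has eigenvalues $\zeta^{\pm1}$, where $\zeta\ne\pm1$ is a root of unity. Put $\lambda=\operatorname{Tr}(PQ|_V)$. The trace of this product is
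$$4\lambda-2=\zeta+\zeta^{-1}.$$
Thus $\lambda$ is algebraic, and all its Galois conjugates lie in the open interval $(0,1)$.

Now take $t=(12)$ and $t'=(23)$. The subspace $V\otimes\mathbf C^3$ is invariant under $g_{t,t'}$. Since $\operatorname{Tr}(\pi_t\pi_{t'})=1/4$, formula (3.1) gives
$$\operatorname{Tr}\bigl(g_{t,t'}|_{V\otimes\mathbf C^3}\bigr)=6-2-2+4\lambda\cdot\tfrac14=2+\lambda .$$
The left side is a sum of roots of unity, so $\lambda$ is an algebraic integer. Its norm is then an integer strictly between $0$ and $1$, which is absurd. ∎

**3.2. Rigidity of slices.** From now on $k=2$, and we write $\sigma,\tau$ for the two exchanges. Let $q_j:X\to Y_j\subset X$ be the projections of the second decomposition. For a point $c$ of $X$ we have
$$\tau(c,0)=(q_2c,\;q_1c). \tag{3.2}$$

**3.2.1. Proposition.** *If $TX_i=TY_i$ for $i=1,2$, then $S(X_i)=S(Y_i)$ for $i=1,2$.*

**Proof.** Here $P=Q$, so $\varphi=\sigma\tau$ is an automorphism of $f\oplus f$ tangent to the identity. The subgerm $S(X_1)\times0$ is a critical slice of the decomposition
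$$X^2=X_1\times X_2\times X_1\times X_2 .$$
By Proposition 2.2.1 a), it is preserved by $\varphi$. Since $\tau=\sigma\varphi$, we obtain
$$\tau\bigl(S(X_1)\times0\bigr)=\sigma\bigl(S(X_1)\times0\bigr)=0\times S(X_1).$$
By (3.2), $q_2c=0$ for every point $c$ of $S(X_1)$. Hence $S(X_1)\subset Y_1\cap C_f=S(Y_1)$. The other inclusions follow by symmetry. ∎

**3.3. Refinement.** We now drop the assumption on the tangent spaces. The next step is to apply Proposition 3.2.1 to $f\oplus f$ in place of $f$.

**3.3.1. Proposition.** *Put $S=S(X_1)$ and $S_j=S\cap Y_j$. With respect to the product structure $X=Y_1\times Y_2$, we have*
$$S=S_1\times S_2 .$$

**Proof.** Consider the decomposition
$$X^2=(X_1\times X_1)\times(X_2\times X_2)$$
of $f\oplus f$. Its first critical slice is $S\times S$. Transporting it by the automorphism $\tau$, we get another decomposition of $f\oplus f$, whose first critical slice is $\tau(S\times S)$.

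By (3.1) and Proposition 3.1.1, $d\tau$ commutes with $P\otimes1$. Hence the factors of these two decompositions have the same tangent spaces. Proposition 3.2.1 gives
$$\tau(S\times S)=S\times S .$$

This means that, for any two points $c,c'$ of $S$, the point with $Y$-components $(q_1c',q_2c)$ lies in $S$. In particular, $S_1\times S_2\subset S$. Taking $c=0$ or $c'=0$, we also get $q_j(S)\subset S_j$, which is the opposite inclusion. ∎

**3.3.2. Corollary.** *If $f|_{X_1}$ is indecomposable, then $TX_1\subset TY_1$ or $TX_1\subset TY_2$.*

**Proof.** Put $T_j=TX_1\cap TY_j$. By Proposition 3.1.1, $TX_1=T_1\oplus T_2$. By (1.2), $TS_j=T_j$.

Choose a hull $Z_j$ of $S_j$ inside $Y_j$, and put
$$N=Z_1\times Z_2\subset Y_1\times Y_2 .$$
Then $TN=TX_1$, and $N\supset S$ by Proposition 3.3.1. Lemma 1.2.2 gives
$$f|_{X_1}\sim f|_N=f|_{Z_1}\oplus f|_{Z_2}.$$
Since the left side is indecomposable, one of the spaces $T_j=TZ_j$ is zero. ∎

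**3.4. Proof of Theorem 0.2.1.** We apply the preceding results to the two-term decompositions obtained by separating one factor from the product of the others.

By Corollary 3.3.2, for all $i,j$ the space $TX_i$ lies either in $TY_j$ or in the sum of the remaining $TY_l$. The second alternative cannot hold for every $j$, because those sums have zero intersection. So each $TX_i$ is contained in some $TY_j$. By symmetry, this $TY_j$ is contained in some $TX_{i'}$, and necessarily $i'=i$. Thus $r=s$ and, after renumbering, $TX_i=TY_i$.

Proposition 3.2.1 now gives $S(X_i)=S(Y_i)$. Hence Lemma 1.2.2 applies to $N=Y_i$. It provides isomorphisms $\psi_i:X_i\to Y_i$ with $d\psi_i=\mathrm{id}$ and $f\circ\psi_i=f|_{X_i}$. Their product
$$\psi:\ X_1\times\dots\times X_r\to Y_1\times\dots\times Y_r$$
is tangent to the identity. It preserves $f$, because $f$ is additive in both product structures. ∎

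**3.5. Proof of Theorem 0.1.1.** On each side, collect the summands $\pm z^2$, the summands $0_1$, and the essential summands. By 1.3, this gives two presentations of the form described in Lemma 1.3.1.

That lemma shows that the numbers of summands $0_1$ agree. The quadratic summands agree as well: they are counted by the rank over $\mathbf C$, and by the rank and the signature over $\mathbf R$. Finally, the two sums of essential summands are equivalent, and Theorem 0.2.1 applies to them. ∎

**3.6. Symmetries.** Denote by $L(f)\subset GL(TX)$ the group of linear parts of automorphisms of $f$.

**3.6.1. Corollary.** *Let $f=\bigoplus_\alpha f_\alpha^{\oplus m_\alpha}$, where the $f_\alpha$ are essential, indecomposable and pairwise inequivalent. Then*
$$L(f)=\prod_\alpha L(f_\alpha)\wr S_{m_\alpha}.$$

**Proof.** The right side is clearly contained in the left side. An automorphism $\varphi$ of $f$ transports the given decomposition to another one. Let $\psi$ be the automorphism supplied by Theorem 0.2.1 for these two decompositions. Then $\psi^{-1}\varphi$ is a product of equivalences between summands, and it has the same linear part as $\varphi$. ∎

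## §4. Formal, analytic and smooth germs

**4.1. Convergence.** We use Artin's approximation theorem [A]: a formal solution of a system of real or complex analytic equations agrees, to any prescribed order, with a convergent solution. In particular, a formal equivalence between two convergent germs can be replaced by a convergent one with the same linear part.

This does not apply directly to the equation $f\circ\varphi=g(x)+h(y)$, since the unknown series $g$ and $h$ are required to depend on separate sets of variables. Critical slices remove this difficulty.

**4.1.1. Theorem.** *An indecomposable analytic germ is indecomposable as a formal series. Consequently, the summands of any formal decomposition of an analytic germ are formally equivalent to the summands of an analytic decomposition.*

**Proof.** The second assertion follows from the first and the formal case of Theorem 0.1.1. For the first, we may assume by 1.3 that the germ $f$ is essential.

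Suppose that $f=f_1\oplus f_2$ is a formal decomposition, with factors $X_1,X_2$. Let $\sigma$ be the corresponding formal exchange on $X^2$. By Artin's theorem, $f\oplus f$ has a convergent automorphism $\sigma'$ with $d\sigma'=d\sigma$. Write $\sigma'=\varphi\sigma$, where $\varphi$ is a formal automorphism tangent to the identity. By Proposition 2.2.1 a), $\varphi$ preserves the critical slice $0\times C_f$.

For a point $c$ of $C_f$, we therefore have
$$\sigma'(c,0)\in0\times C_f\iff\sigma(c,0)\in0\times C_f\iff c\in X_1 .$$
The first condition is given by convergent equations. So $S(X_1)$ is a convergent subgerm, and the same holds for $S(X_2)$.

Choose convergent hulls $N_i$ of $S(X_i)$. By the formal case of Lemma 1.2.2, $f|_{N_i}$ is formally equivalent to $f_i$. Thus $f$ is formally equivalent to the convergent germ $f|_{N_1}\oplus f|_{N_2}$. A second application of Artin's theorem makes this equivalence analytic, contrary to the indecomposability of $f$. ∎

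**4.2. Smooth germs.** Consider real $C^\infty$ germs with $f(0)=0$ and $df(0)=0$ which satisfy, near the origin,
$$|\operatorname{grad}f(x)|\ge c\,|x|^N \tag{4.1}$$
for some positive $c$ and $N$. Every germ of finite codimension satisfies (4.1), because its Jacobian ideal contains a power of the maximal ideal.

**4.2.1. Corollary.** *Theorem 0.1.1 holds for $C^\infty$ germs and $C^\infty$ coordinate changes, provided that the sum satisfies (4.1).*

**Proof.** Condition (4.1) is invariant under coordinate changes. It passes to summands by restriction to the axes.

A germ $f$ satisfying (4.1) is equivalent to every germ $g$ with the same Taylor series. This is the standard infinite determinacy theorem (cf. [W]). To see it, put $f_s=f+s(g-f)$ for $0\le s\le1$. The gradients of the $f_s$ satisfy (4.1) uniformly, and $g-f$ is flat. So the field
$$-(g-f)\,\frac{\operatorname{grad}f_s}{|\operatorname{grad}f_s|^2}$$
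extends smoothly by zero to the origin, and its flow trivializes the family $f_s$.

By Borel's lemma, formal series and formal coordinate changes have smooth representatives. It follows that two germs satisfying (4.1) are equivalent exactly when their Taylor series are. It also follows that such a germ is indecomposable exactly when its Taylor series is. Now apply the formal case of Theorem 0.1.1. ∎

## §5. Milnor algebras and tensor products

**5.1. Recognizing a direct sum.** In this section $f\in\mathfrak m^3$ is a complex analytic germ with an isolated critical point. Let $Q_f=\mathcal O/J_f$ be its Milnor algebra and $[f]\in Q_f$ the class of $f$. For a direct sum,
$$Q_{g\oplus h}=Q_g\otimes Q_h,\qquad [g\oplus h]=[g]\otimes1+1\otimes[h].$$
The converse also holds. For related criteria, see [F] in the homogeneous case and [E] for certain quasi-homogeneous germs.

**5.1.1. Theorem.** *Let $A,B$ be local algebras different from $\mathbf C$, and let $a,b$ be elements of their maximal ideals. Suppose that*
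$$(Q_f,[f])\cong(A\otimes B,\ a\otimes1+1\otimes b).$$
*Then $f\sim g\oplus h$, where $(Q_g,[g])\cong(A,a)$ and $(Q_h,[h])\cong(B,b)$.*

**Proof.** Lift minimal systems of generators of the maximal ideals of $A$ and $B$ to functions $x$ and $y$. Since $J:=J_f\subset\mathfrak m^2$, these functions form a coordinate system. We have
$$J=I'\mathcal O+I''\mathcal O,\qquad A=\mathbf C\{x\}/I',\qquad B=\mathbf C\{y\}/I'',$$
with $I'\subset(x)^2$ and $I''\subset(y)^2$. Restriction to the two axes gives an isomorphism
$$J/\mathfrak mJ\cong I'/(x)I'\ \oplus\ I''/(y)I''. \tag{5.1}$$
The left side has dimension $n$. Each term on the right has dimension at least the corresponding number of variables. Hence $I'$ and $I''$ are complete intersection ideals.

We need the following fact:
$$\text{if $\beta$ and all its partial derivatives lie in $I'$, then $\beta\in(x)I'$.} \tag{5.2}$$
Otherwise $\beta$ belongs to a minimal system of generators of $I'$. The other generators define a curve. On a parametrized branch of this curve, $\beta$ has finite order $e>0$, and every element of $I'$ has order at least $e$. But the derivative of $\beta$ along the branch has order $e-1$, which is a contradiction. The analogue of (5.2) holds for $I''$.

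Put
$$g=f(x,0),\qquad h=f(0,y),\qquad w=f-g-h .$$
The assumption on $[f]$ shows that $g$ and $h$ represent $a$ and $b$, and that $w\in J$. Since $w$ vanishes on both axes, (5.1) gives $w\in\mathfrak mJ$.

The partial derivatives of $g$ lie in $I'$, and those of $h$ lie in $I''$. So the partial derivatives of $w$ lie in $J$. We claim that they lie in $\mathfrak mJ$.

The derivative $\partial_{y_j}w$ vanishes on $x=0$. Its restriction to $y=0$ is $\beta=(\partial_{y_j}f)(x,0)\in I'$. Moreover,
$$\partial_{x_i}\beta=\partial_{y_j}(\partial_{x_i}f)\big|_{y=0}\in I',$$
because $\partial_{x_i}f\in I'\mathcal O+I''\mathcal O$ and $I''\subset(y)^2$. By (5.2) and (5.1), $\partial_{y_j}w\in\mathfrak mJ$. The derivatives $\partial_{x_i}w$ are treated in the same way.

Now put $f_s=f-sw$, and let $p_s$ be its column of partial derivatives. We have shown that $p_s=(1-sM)p_0$ and $w=\xi^tp_0$, where the matrix $M$ and the column $\xi$ have entries in $\mathfrak m$. Therefore
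$$w=\xi^t(1-sM)^{-1}p_s=v_sf_s,$$
where $v_s$ is a holomorphic family of vector fields vanishing at the origin. Its flow for $0\le s\le1$ gives $f\sim g\oplus h$. Finally, $J_{g\oplus h}=J$, so $J_g=I'$ and $J_h=I''$. ∎

Thus the finest decomposition of $f$ can be read off from the pair $(Q_f,[f])$. By Theorem 0.1.1, this pair factors uniquely into indecomposable pairs. If $f$ is quasi-homogeneous, then $[f]=0$, and $f$ is a direct sum exactly when its Milnor algebra is a non-trivial tensor product.

**5.2. Frobenius manifolds.** A primitive form of K. Saito makes the base $M_f$ of the miniversal unfolding of $f$ into a Frobenius manifold with flat identity $e$ and Euler field $E$. We use three known facts.

a) The tangent algebra of $M_f$ at the origin is $Q_f$, and $E(0)=[f]$ (see [He]).

b) The tangent algebra at the origin of a tensor product $M'\otimes M''$ is the tensor product of the two tangent algebras, and $E(0)=E'(0)\otimes e''+e'\otimes E''(0)$ (see [Ka]).

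c) If the primitive form of $g\oplus h$ is chosen to restrict to the product of those of $g$ and $h$, then $M_{g\oplus h}\cong M_g\otimes M_h$ (see [M], 2.5 and Theorem 3.2.3).

**5.2.1. Corollary.** *The germ $f$ is decomposable if and only if, for some primitive form, $M_f$ with its identity and Euler field is a tensor product of two Frobenius manifolds of dimension greater than one.*

**Proof.** If $f$ is decomposable, apply c). Both summands have order at least three, so their Milnor numbers exceed one.

Conversely, a) and b) give $Q_f\cong A\otimes B$ with $[f]=a\otimes1+1\otimes b$. The algebras $A$ and $B$ are local, because $Q_f$ is. Since $[f]$ is nilpotent, we can add opposite constants to $a$ and $b$ so that both lie in the maximal ideals. Theorem 5.1.1 now applies. ∎
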